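\documentclass{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\too}{\longrightarrow}
\newcommand{\dg}{\mathrm{dg}}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\Hom}{Hom}
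\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tel}{Tel}
\DeclareMathOperator{\colim}{colim}

\title[Rational $K$-theory and triangulated categories]{Rational $K$-theory is not an invariant of triangulated categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16E45, 16E50, 18G80, 19D50, 19D55}
\keywords{Triangulated category, dg enhancement, algebraic $K$-theory, cyclic homology, Toeplitz algebra, von Neumann regular ring.}

\begin{document}

\begin{abstract}
Schlichting showed that two models of one triangulated category can have different algebraic $K$-groups. His models are not linear over a common field, and their $K$-groups differ only by torsion. We prove that neither restriction is essential. We construct a single $\bbQ$-linear triangulated category such that every sequence $(W_n)_{n\geq 3}$ of countable $\bbQ$-vector spaces is the sequence of $K$-groups of one of its dg enhancements. Over an arbitrary field, we construct a triangulated category with one enhancement whose $K$-theory vanishes and another whose $K_3$ does not. It follows that no $K$-theory of triangulated categories satisfies both agreement and localization, even rationally, and that cyclic homology also depends on the enhancement.
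\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection*{Dg enhancements}
Let $k$ be a field and $\cT$ a $k$-linear triangulated category. A \emph{dg enhancement} of $\cT$ is a pretriangulated dg $k$-category $\cC$ together with a $k$-linear triangle equivalence $H^0(\cC)\simeq\cT$; see \cite{Keller}. For instance, the triangulated category $\perf(A)$ of perfect modules over a dg algebra $A$ has a canonical enhancement $\perf_\dg(A)$. We write $K(A)$ for the nonconnective algebraic $K$-theory spectrum of this enhancement.

\subsection*{The invariance problem}
The group $K_0(A)$ is defined in terms of $\perf(A)$ alone. By the work of Thomason--Trobaugh \cite{TT}, a triangle equivalence which comes from a map of enhancements preserves the other $K$-groups too. It is natural to ask whether an arbitrary triangle equivalence does so. Neeman proved that the $K$-theory of an abelian category can be recovered from its bounded derived category; see the survey \cite{Neeman-survey}. In general, however, the answer is negative.

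\begin{example}[Schlichting]\label{ex:Schlichting}
For an odd prime $p$, the stable module categories of $\bbZ/p^2$ and $\mathbb{F}_p[\epsilon]/\epsilon^2$ are triangle equivalent, but their models have different $K_4$; see \cite{Schlichting} and also \cite{DS,MR}. The first model is not linear over a field, and the difference disappears after tensoring with $\bbQ$.
\end{example}

This example leaves two forms of the problem unanswered:
\begin{itemize}
\item[(a)] Does the triangulated category determine \emph{rational} $K$-theory?
\item[(b)] Does it determine $K$-theory when all enhancements are linear \emph{over a field}?
\end{itemize}
To our knowledge both have remained open. Enhancements over a field need not be unique, by Rizzardo--Van den Bergh \cite{RVdB}, but this by itself does not distinguish their $K$-groups.

\subsection*{Statement of results}
Our main result answers (a) negatively. It shows that, from degree three on, the rational $K$-groups can be prescribed freely while the triangulated category stays fixed.

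\begin{theorem}\label{thm:main}
Let $\kappa$ be an infinite cardinal. There is an essentially small, idempotent complete, $\bbQ$-linear triangulated category $\cT$ with the following property. For every sequence $W=(W_n)_{n\geq3}$ of $\bbQ$-vector spaces of dimension at most $\kappa$, there is a dg $\bbQ$-algebra $A_W$ such that $\perf(A_W)$ is triangle equivalent to $\cT$ and
\[
K_n(A_W)\simeq
\begin{cases}
W_n & \text{if } n\geq 3,\\
0 & \text{if } n\leq 2.
\end{cases}
\]
\end{theorem}

In particular, $\cT$ has continuum many enhancements whose $K$-groups all have finite rank and which are pairwise distinguished by these ranks. Our second result answers (b) negatively over every field. We write $H(A)$ for the homology of a dg algebra $A$, regarded as a dg algebra with zero differential.

\begin{theorem}\label{thm:field}
For every field $k$ there is a dg $k$-algebra $A$ such that:
\begin{itemize}
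\item[(i)] there is a $k$-linear triangle equivalence $\perf(A)\simeq\perf(H(A))$;
\item[(ii)] $K_n(A)=0$ for all $n\in\bbZ$;
\item[(iii)] $K_3(H(A))$ is isomorphic to the additive group of the field $k(x_1,x_2,\ldots)$.
\end{itemize}
\end{theorem}

Thus even the vanishing of $K$-theory is not a property of the triangulated category.

\begin{remark}
We do not decide whether $K_1$ and $K_2$ depend on the enhancement. Our categories are not $\Hom$-finite, and we make no claim about that case.
\end{remark}

\section{Applications}

\subsection*{$K$-theory of triangulated categories}
Schlichting deduced from Example~\ref{ex:Schlichting} that Quillen's $K$-theory has no extension to triangulated categories which satisfies localization. Working over a field, or with rational coefficients, does not remove the obstruction.

\begin{corollary}\label{cor:nogo}
Let $k$ be a field. There are no functors $K'_2,K'_3$, from small $k$-linear triangulated categories to abelian groups, which invert equivalences and satisfy the following two conditions:
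\begin{itemize}
\item[(i)] \textup{(Agreement)} For $n=2,3$ there are isomorphisms $K'_n(\cD^b(\cE))\simeq K_n(\cE)$, natural in the $k$-linear exact category $\cE$.
\item[(ii)] \textup{(Localization)} Every Verdier quotient $\cT''=\cT/\cT'$ yields an exact sequence
\[
K'_3(\cT')\too K'_3(\cT)\too K'_3(\cT'')\too K'_2(\cT')\too K'_2(\cT).
\]
\end{itemize}
If $k$ has characteristic zero, the same holds with $K_n(\cE)\otimes\bbQ$ in place of $K_n(\cE)$.
\end{corollary}

\subsection*{Cyclic homology}
The enhancements of Theorem~\ref{thm:main} also have prescribed cyclic homology over $\bbQ$.

\begin{proposition}\label{prop:HC}
For the dg algebras $A_W$ constructed below, we have $HC_n(A_W)\simeq W_{n+1}$ if $n\geq2$, and $HC_n(A_W)=0$ otherwise.
\end{proposition}

By Connes' exact sequence, the Hochschild homology of $A_W$ therefore vanishes exactly when $W=0$.

\subsection*{Related work}
The category $\cT$ has only split triangles, and its enhancements differ by higher Hochschild classes of a function field. These two features already occur in the example of Rizzardo--Van den Bergh \cite{RVdB}. Ramzi--Sosnilo--Winges \cite{RSW} proved that every spectrum is the $K$-theory of some stable category; there the homotopy category varies with the spectrum.

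Our main tool is a dg version of Pimsner's Toeplitz algebra \cite{Pimsner}. For the $K$-theory of its ring-theoretic relatives see \cite{ABC,Lescure}, and for the graded regularity of Leavitt path algebras see \cite{Hazrat}. In Step~II below we present the Toeplitz algebra as a localization and analyze the cones which generate the kernel. Tabuada \cite[\S4]{Tabuada} applies this technique to dg orbit categories, where $\mathbb{A}^1$-homotopy invariance discards the terms of nonzero weight. Here the term of weight one is the one we keep. We isolate it by an inductive limit of matrix algebras along twisted diagonal embeddings, a familiar device from operator algebras.

\section{Preliminaries}

Complexes are graded homologically, $[1]$ raises degrees by one, and modules are right modules. We use the following standard properties of $K$-theory and cyclic homology \cite{Keller,BGT}. They are Morita invariant, commute with filtered colimits, and are \emph{localizing}, that is, they send short exact sequences of dg categories to cofiber sequences. A direct sum of functors induces the sum of the corresponding maps, and the shift induces $-1$.

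\subsection{Graded regular algebras}
A graded algebra $H$ is \emph{graded regular} if for every homogeneous $a$ there is a homogeneous $b$ with $aba=a$. As in the ungraded case, this is equivalent to the following condition: every homogeneous map between finitely generated graded projective modules has kernel and image which are direct summands. Hence graded regularity passes to graded matrix algebras. It also passes to filtered colimits.

\begin{lemma}\label{lem:split}
Let $A$ be a dg $k$-algebra such that $H(A)$ is graded regular. Then there is a $k$-linear triangle equivalence $\perf(A)\simeq\perf(H(A))$.
\end{lemma}

\begin{proof}
Let $\cP\subseteq\perf(A)$ consist of the summands of finite sums of shifts of $A$. Homology is an equivalence from $\cP$ to the category of finitely generated graded projective $H(A)$-modules, and it commutes with the shift. By regularity, every morphism of $\cP$ is isomorphic to a direct sum of an identity, a morphism $Y\to0$, and a morphism $0\to Z$. So $\cP$ is closed under cones, and $\cP=\perf(A)$. Moreover, up to isomorphism, the distinguished triangles are exactly the direct sums of triangles in which one vertex is zero and the opposite map is invertible. This description of $\perf(A)$ depends only on $H(A)$.
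\end{proof}

\subsection{Telescopes}\label{sec:tel}
Let a group $G$ act on a dg $k$-algebra $A$. Consider an element $e\in\bbZ[G]$, with a chosen nonempty expression
\[
e=g_1+\cdots+g_r-h_1-\cdots-h_t\qquad (g_a,h_b\in G).
\]
Put $U_e:=k^r\oplus k^t[1]$. We have a unital morphism of dg algebras
\[
\rho_e\colon A\too \End_k(U_e)\otimes A,\qquad a\mapsto \mathrm{diag}(g_1a,\ldots,g_ra,h_1a,\ldots,h_ta).
\]
Given a sequence $\mathbf e=(e_1,e_2,\ldots)$ of such elements, set
\[
\Tel_{\mathbf e}(A):=\colim_i\ \End_k(U_{e_1})\otimes\cdots\otimes\End_k(U_{e_i})\otimes A,
\]
with transition maps $\mathrm{id}\otimes\rho_{e_{i+1}}$.

\begin{lemma}\label{lem:tel}
\begin{itemize}
\item[(i)] We have $H(\Tel_{\mathbf e}(A))\simeq\Tel_{\mathbf e}(H(A))$. This algebra is graded regular if $H(A)$ is.
\item[(ii)] We have $K_n(\Tel_{\mathbf e}(A))\simeq\colim\big(K_n(A)\xrightarrow{e_1}K_n(A)\xrightarrow{e_2}\cdots\big)$, and likewise for cyclic homology.
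\end{itemize}
\end{lemma}

\begin{proof}
Item (i) is immediate. For (ii), the bimodule $U_e\otimes A$ is a Morita equivalence between $\End_k(U_e)\otimes A$ and $A$. Under it, extension of scalars along $\rho_e$ becomes the functor $X\mapsto\bigoplus_a (g_a)_!X\oplus\bigoplus_b (h_b)_!X[1]$, which induces $e$ on $K_n(A)$. The same applies to each transition map. Now pass to the colimit.
\end{proof}

\subsection{Toeplitz dg algebras}\label{sec:toeplitz}
Let $F$ be a field containing $k$. By a \emph{bimodule} we mean a module over $F\otimes_kF$. Let $V$ be a complex of bimodules concentrated in degrees $\geq1$; no finiteness is assumed. Let $V^*$ be its dual complex. Thus $(V^*)_{-n}$ consists of the right $F$-linear maps $\phi\colon V_n\to F$, and $(a\phi b)(v)=a\phi(bv)$. Evaluation $V^*\otimes_FV\to F$ is a morphism of complexes of bimodules. We write $T_F(-)$ for the tensor algebra over $F$, and put
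\[
T^+:=T_F(V),\qquad T^-:=T_F(V^*).
\]

\begin{definition}
The \emph{Toeplitz dg algebra} of $V$ is
\[
C(V):=T_F(V\oplus V^*)\big/\big(\phi v-\phi(v)\ :\ \phi\in V^*,\ v\in V\big).
\]
\end{definition}

An \emph{automorphism of $(F,V)$} is a $k$-automorphism $g$ of $F$, together with a chain automorphism $g$ of $V$ such that $g(avb)=g(a)g(v)g(b)$. It acts on $V^*$ by $\phi\mapsto g\phi g^{-1}$. Hence it acts on $C(V)$, compatibly with the map $T^+\to C(V)$.

\begin{lemma}\label{lem:normal}
Multiplication $T^+\otimes_FT^-\to C(V)$ is an isomorphism of complexes. There is an isomorphism of graded algebras $C(H(V))\simeq H(C(V))$, compatible with automorphisms of $(F,V)$.
\end{lemma}

\begin{proof}
The relations show that multiplication is surjective. Define an action on $T^+\otimes_FT^-$ by letting $F$ and $V$ act by left multiplication, and letting $\phi\in V^*$ act by
\[
\phi\cdot(vx\otimes y):=\phi(v)x\otimes y,\qquad \phi\cdot(a\otimes y):=1\otimes\phi ay
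\]
for $v\in V$, $x\in T^+$, $y\in T^-$, $a\in F$. The relations hold, so this is a left $C(V)$-module. Since $xy\cdot(1\otimes1)=x\otimes y$, multiplication is injective.

Since $F$ is a field, $H(V^*)=H(V)^*$, and homology commutes with $\otimes_F$. The inclusions of $F$, $V$ and $V^*$ induce an algebra map $C(H(V))\to H(C(V))$. By the first claim, it is bijective.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We prove Theorem~\ref{thm:main} in four steps:
\begin{itemize}
\item[(i)] We show that $H(C(V))$ is graded regular. The relevant triangulated categories then depend only on $H(V)$.
\item[(ii)] We show that $C(V)$ and $T^+$ have the same $K$-theory.
\item[(iii)] We identify the weight one part of this $K$-theory with the Hochschild homology of $F$ with coefficients in $V$.
\item[(iv)] We exhibit complexes $V$ with fixed homology and prescribed Hochschild homology.
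\end{itemize}
In Steps I and II the field $k$ is arbitrary, and $(F,V)$ is as in \S\ref{sec:toeplitz}.

\subsection*{Step I: Regularity}

\begin{proposition}\label{prop:regular}
The graded algebra $H(C(V))$ is graded regular.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:normal} we may assume that $V$ has zero differential. Then $C(V)=\bigoplus_{i,j\geq0}C^{i,j}$, where $C^{i,j}:=T^+_i\otimes_FT^-_{-j}$ and subscripts denote homological degrees. Note that $T^+_0=T^-_0=F$.

In the product of a word in $V^*$ by a word in $V$, letters contract until one of the words is used up. Hence $T^-_{-j}T^+_i$ is contained in $T^+_{i-j}$ if $i\geq j$, and in $T^-_{i-j}$ if $i\leq j$. Consequently
\begin{equation}\label{eq:product}
C^{i,j}\,C^{i',j'}\subseteq C^{i+i'-m,\ j+j'-m},\qquad m:=\min(j,i').
\end{equation}

Multiplication $T^-_{-j}\times T^+_j\to F$ is nondegenerate on both sides. Indeed, it is a direct sum of tensor products of the evaluation pairings of the $V_n$. For a nondegenerate pairing over a field, every finite linearly independent family on either side has a dual family on the other side, and this implies that tensor products of such pairings are again nondegenerate.

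Call a homogeneous element $a$ regular if $aba=a$ for some homogeneous $b$. Fix a degree $d$ and an integer $J$. We prove, by descending induction on $j$, that every element
\[
a=\sum_{l=j}^J a_l,\qquad a_l\in C^{l+d,l},
\]
is regular. This is clear for $j>J$. Otherwise write $a_j=\sum_r x_ry_r$, where the $x_r\in T^+_{j+d}$ are right linearly independent and the $y_r\in T^-_{-j}$ are left linearly independent. Choose $x'_r\in T^-_{-j-d}$ and $y'_r\in T^+_j$ with $x'_rx_t=y_ry'_t=\delta_{rt}$. Put $b:=\sum_ry'_rx'_r\in C^{j,j+d}$. Then $a_jba_j=a_j$. By \eqref{eq:product}, for $l,l'\geq j$ we have
\[
a_l\,b\,a_{l'}\in C^{M+d,M},\qquad M:=\max(l,l').
\]
Therefore $a-aba$ lies in $\bigoplus_{l=j+1}^JC^{l+d,l}$. By induction, there is a homogeneous $c$ of degree $-d$ with $(a-aba)c(a-aba)=a-aba$. It follows that
\[
a=a\big(b+(1-ba)c(1-ab)\big)a.\qedhere
\]
\end{proof}

\subsection*{Step II: Localization}
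Write $C:=C(V)$. Let $\Lambda$ be the dg category with objects $0,1,2$ whose nonzero morphism complexes are
\begin{gather*}
\Lambda(i,i)=F,\qquad \Lambda(0,1)=F\oplus V,\qquad \Lambda(1,2)=F\oplus V^*,\\
\Lambda(0,2)=F\oplus V\oplus V^*.
\end{gather*}
These are subcomplexes of $C$, and the composition $g\circ f$ is the product $gf$ in $C$. Let $\Lambda'$ be the full dg subcategory on the objects $0$ and $1$. The inclusions define a dg functor $\pi\colon\Lambda\to C$, which restricts to a dg functor $\Lambda'\to T^+$.

We display a $\Lambda$-module $X$ as the triple $(X(0),X(1),X(2))$. The morphisms $1\in\Lambda(i-1,i)$ give inclusions $P_0\subseteq P_1\subseteq P_2$ between the representable modules $P_i:=\Lambda(-,i)$. Put
\[
S_1:=P_1/P_0=(V,F,0),\qquad S_2:=P_2/P_1=(V^*,V^*,F).
\]
All these modules are perfect and carry a left action of $F$. Let $\cN'$, $\cS$ and $\cN$ be the thick dg subcategories of $\perf_\dg(\Lambda)$ generated by $S_1$, by $S_2$, and by both, respectively.

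\begin{proposition}\label{prop:ses}
We have a morphism of short exact sequences of dg categories
\begin{equation}\label{eq:ses}
\begin{gathered}
\xymatrix@R=1.5em{
0\ar[r]&\cN'\ar[r]\ar[d]&\perf_\dg(\Lambda')\ar[r]\ar[d]&\perf_\dg(T^+)\ar[r]\ar[d]&0\\
0\ar[r]&\cN\ar[r]&\perf_\dg(\Lambda)\ar[r]^-{\pi_!}&\perf_\dg(C)\ar[r]&0.
}
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
Commutativity is clear. We have $\pi_!S_1=\pi_!S_2=0$, so the module $\pi^*C=(C,C,C)$ is right orthogonal to the localizing subcategory $\mathcal L\subseteq\cD(\Lambda)$ generated by $S_1$ and $S_2$. We claim that $\pi^*C/P_0$ belongs to $\mathcal L$.

In this proof, $T^{\leq a}\subseteq T^+$ denotes the span of the words of length at most $a$, and $C^{\leq b}:=\bigoplus_{c\leq b}T^+\otimes_F(V^*)^{\otimes_Fc}$. For $a,b\geq0$, consider the submodules
\[
X^a:=(T^{\leq a},\,T^{\leq a-1},\,0),\qquad Y^b:=(C^{\leq b},\,C^{\leq b},\,C^{\leq b-1})
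\]
of $\pi^*C$. We have $X^0=P_0$, $\bigcup_aX^a=Y^0$, and $\bigcup_bY^b=\pi^*C$. By Lemma~\ref{lem:normal}, multiplication induces isomorphisms
\[
V^{\otimes_Fa}\otimes_FS_1\simeq X^{a+1}/X^a,\qquad
T^+\otimes_F(V^*)^{\otimes_Fb}\otimes_FS_2\simeq Y^{b+1}/Y^b.
\]
Since $F$ is a field, these modules are quasi-isomorphic to direct sums of shifts of $S_1$ and of $S_2$, respectively. This proves the claim.

It follows that the graded endomorphism algebra of $P_0$ in $\cD(\Lambda)/\mathcal L$ is $H(\RHom(P_0,\pi^*C))=H(C)$, the identification being induced by $\pi_!$. In this quotient the three modules $P_i$ are isomorphic, so $P_0$ is a compact generator. Hence $\pi_!$ induces an equivalence $\cD(\Lambda)/\mathcal L\simeq\cD(C)$. Passing to compact objects \cite[Thm.~2.1]{Neeman} shows that the bottom row is exact. The same argument, with the filtration $X^a$ alone, applies to the top row.
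\end{proof}

\begin{lemma}\label{lem:cofiber}
For every localizing invariant $E$, the cofiber of $E(T^+)\to E(C)$ is equivalent to the cofiber of the map $E(\cS)\to E(F)$ induced by $X\mapsto X(2)$. This equivalence is compatible with automorphisms of $(F,V)$.
\end{lemma}

\begin{proof}
The complex $\RHom(S_i,X)$ is the fiber of the map $X(i)\to X(i-1)$ given by the morphism $1$. In particular $\RHom(S_1,S_2)=0$, so $\cS\to\cN/\cN'$ is a Morita equivalence. Also, $X\mapsto X(2)$ identifies $\perf_\dg(\Lambda)/\perf_\dg(\Lambda')$ with $\perf_\dg(F)$. Now apply $E$ to \eqref{eq:ses} and take vertical cofibers. The automorphisms of $(F,V)$ act on the whole diagram.
\end{proof}

\begin{proposition}\label{prop:K}
The map $K(T^+)\to K(C(V))$ is an equivalence.
\end{proposition}

\begin{proof}
The complex $\RHom(S_2,S_2)$ is the fiber of the zero map $F\to V^*$, and $V^*$ lies in degrees $\leq-1$. Hence $\End(S_2)=F$, and $\Hom(S_2,S_2[n])=0$ for $n<0$ and for $n=1$. So $\cS$ has a bounded $t$-structure whose heart consists of the finite direct sums of copies of $S_2$.

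The nonconnective theorem of the heart \cite[Thm.~1.3]{AGH} states that a stable category with a bounded $t$-structure and noetherian heart has the same $K$-theory as its heart. Thus the functor $-\otimes_FS_2\colon\perf_\dg(F)\to\cS$ induces an equivalence on $K$-theory. Its composite with $X\mapsto X(2)$ is the identity. Therefore $K(\cS)\to K(F)$ is an equivalence, and Lemma~\ref{lem:cofiber} concludes the proof.
\end{proof}

\subsection*{Step III: Weights}
For the rest of this section, $k=\bbQ$. We write
\[
HH(F;V):=F\otimes^{\mathbf L}_{F\otimes_\bbQ F}V.
\]
Let $s$ be the automorphism of $(F,V)$ which is the identity on $F$ and multiplication by $2$ on $V$.

\begin{proposition}\label{prop:weights}
For each $n\in\bbZ$ there is a decomposition
\[
K_n(C(V))\otimes\bbQ\simeq\bigoplus_{w\geq0}K_n^{(w)},
\]
where $s$ acts on $K_n^{(w)}$ by $2^w$, and there is an isomorphism $K_n^{(1)}\simeq HH_{n-1}(F;V)$. Both are compatible with automorphisms of $(F,V)$.
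\end{proposition}

\begin{proof}
By Proposition~\ref{prop:K} we may replace $C(V)$ by $T^+$. The augmentation $T^+\to F$ is a split map of connective dg algebras, and it is an isomorphism on $H_0$. Goodwillie's theorem \cite{Goodwillie} identifies, naturally, the rational relative $K$-theory of such a map with its relative cyclic homology shifted by one. Therefore
\[
K_n(T^+)\otimes\bbQ\simeq(K_n(F)\otimes\bbQ)\oplus HC_{n-1}(T^+,F).
\]
This also holds for $n\leq0$, where the relative $K$-groups vanish \cite[Thm.~9.53]{BGT}. We let $K_n^{(0)}$ be the first summand.

Cyclic homology is computed by Connes' complex, whose terms are the cyclic coinvariants of $(T^+)^{\otimes_\bbQ(m+1)}$. Grade it by the total number $w$ of letters from $V$. The relative complex is the sum of the parts of weight $w\geq1$, and $s$ acts on the part of weight $w$ by $2^w$. In weight one, exactly one tensor factor is $V$ and the others are $F$. Rotating that factor to the front identifies this part with the Hochschild complex $\{V\otimes_\bbQ F^{\otimes_\bbQ m}\}_{m\geq0}$.
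\end{proof}

\subsection*{Step IV: The complement of the diagonal}
Let $F:=\bbQ(x,y)$ and $O:=F\otimes_\bbQ F$. Put
\[
\epsilon_1:=x\otimes1-1\otimes x,\qquad \epsilon_2:=y\otimes1-1\otimes y.
\]
Consider the following complex of bimodules, placed in degrees $1$ and $0$:
\[
Z:=\Big(O[\epsilon_1^{-1}]\oplus O[\epsilon_2^{-1}]\too O[(\epsilon_1\epsilon_2)^{-1}]\Big),\qquad (a,b)\mapsto a-b.
\]
The group $\bbZ^2$ acts on $F$ by translating $x$ and $y$. Its diagonal action on $O$ fixes $\epsilon_1$ and $\epsilon_2$. The group $F^\times$ acts on every bimodule by left multiplication, and we let it act trivially on the field $F$. In this way
\[
G:=F^\times\rtimes\bbZ^2
\]
acts by automorphisms of $(F,O)$ and of $(F,Z)$. The automorphism $s$ is given by the central element $2\in F^\times$.

Let $L:=HH_0(F;O)$. As a $G$-module, $L$ is the vector space $F$, on which $F^\times$ acts by multiplication and $\bbZ^2$ by translation.

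Given $W$ as in Theorem~\ref{thm:main}, define
\[
V_W:=\bigoplus_{n\geq3}\Big(Z[n-2]^{\oplus\kappa}\ \oplus\ (O\otimes_\bbQ W_n)[n-1]\Big).
\]
This complex lies in degrees $\geq1$. The group $G$ acts on it, with trivial action on the spaces $W_n$.

\begin{proposition}\label{prop:VW}
\begin{itemize}
\item[(i)] Up to $G$-equivariant isomorphism, the graded bimodule $H(V_W)$ does not depend on $W$.
\item[(ii)] The $G$-module $HH_{n-1}(F;V_W)$ is $L\otimes_\bbQ W_n$ for $n\geq3$, and is zero otherwise.
\end{itemize}
\end{proposition}

\begin{proof}
The ring $O$ is a localization of the polynomial ring $F[\epsilon_1,\epsilon_2]$. So it is factorial, and $\epsilon_1,\epsilon_2$ have no common factor. Hence $H_1(Z)=O$, and
\[
H(V_W)\simeq\bigoplus_{n\geq3}\Big(H_0(Z)[n-2]^{\oplus\kappa}\ \oplus\ \big(O\otimes_\bbQ(\bbQ^{\oplus\kappa}\oplus W_n)\big)[n-1]\Big).
\]
Since $\bbQ^{\oplus\kappa}\oplus W_n\simeq\bbQ^{\oplus\kappa}$, this proves (i).

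The terms of $Z$ are flat over $O$. On each of them $\epsilon_1$ or $\epsilon_2$ is invertible, whereas both act by zero on $F$. Hence $HH(F;Z)=0$. Since $HH(F;O)=L$, item (ii) follows.
\end{proof}

The next lemma will be used to remove the factor $L$.

\begin{lemma}\label{lem:q}
There are elements $q_1,q_2,\ldots\in\bbZ[G]$ such that
\[
\colim\big(L\xrightarrow{q_1}L\xrightarrow{q_2}\cdots\big)\simeq\bbQ.
\]
\end{lemma}

\begin{proof}
Let $u\in L\setminus\bbQ$. A rational function invariant under all integer translations is constant, so $\tau u\neq u$ for some $\tau\in\bbZ^2$. The operator
\[
q(u)\colon L\too L,\qquad z\mapsto\frac{\tau u}{\tau u-u}\cdot z-\frac{u}{\tau u-u}\cdot\tau z
\]
is the action of a difference of two elements of $G$. It fixes $1$ and kills $u$. For $u\in\bbQ$, put $q(u):=1$.

Since $L$ is countable, there is a sequence $(j_i,u_i)_{i\geq1}$, with $0\leq j_i<i$, which runs through all of $\bbN\times L$. Define recursively
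\[
q_i:=q\big(q_{i-1}\cdots q_{j_i+1}(u_i)\big).
\]
Every $q_i$ is the identity on $\bbQ\subseteq L$. Every element of every term of the direct system is eventually mapped into $\bbQ$. So the colimit is $\bbQ$.
\end{proof}

\subsection*{All together}
For $i\geq1$, consider the following elements of $\bbZ[G]$:
\[
p_i:=i\prod_{\substack{-i\leq w\leq i\\ w\neq1}}\big(2^i\,s-2^{i+w}\big),\qquad e_i:=p_i\,q_i.
\]
The element $p_i$ is central, and the sequence $\mathbf e=(e_i)$ does not depend on $W$. (The factors with $w<0$ are needed only for Proposition~\ref{prop:HC}.) Define
\[
A_W:=\Tel_{\mathbf e}\big(C(V_W)\big).
\]

By Lemmas~\ref{lem:tel}(i) and~\ref{lem:normal}, we have $H(A_W)\simeq\Tel_{\mathbf e}(C(H(V_W)))$. By Proposition~\ref{prop:VW}(i), this graded algebra is independent of $W$ up to isomorphism; call it $R$. It is graded regular by Proposition~\ref{prop:regular} and Lemma~\ref{lem:tel}(i). Put $\cT:=\perf(R)$. Lemma~\ref{lem:split} gives a triangle equivalence $\perf(A_W)\simeq\cT$ for every $W$.

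By Lemma~\ref{lem:tel}(ii), $K_n(A_W)$ is the colimit of the groups $K_n(C(V_W))$ along the $e_i$. Since $e_i$ is divisible by $i$, this colimit is unchanged if we first tensor with $\bbQ$. We may therefore use Proposition~\ref{prop:weights}. A summand $K_n^{(w)}$ with $w\neq1$ is killed by $p_i$ for all $i\geq w$, so it does not contribute. On $K_n^{(1)}$, each $p_i$ acts by a nonzero integer. By Proposition~\ref{prop:VW}(ii) and Lemma~\ref{lem:q}, we obtain $K_n(A_W)=0$ for $n\leq2$, and
\[
K_n(A_W)\simeq\colim\big(L\xrightarrow{q_1}L\xrightarrow{q_2}\cdots\big)\otimes_\bbQ W_n\simeq W_n
\]
for $n\geq3$. This proves Theorem~\ref{thm:main}. \qed

\section{Remaining proofs}

\subsection*{Proof of Theorem \ref{thm:field}}
In positive characteristic, Step~III is not available. We use instead the following theorem of Lindenstrauss--McCarthy \cite{LM1,LM2}. Let $V$ be a complex of $F$-bimodules in degrees $\geq1$, and write $K(T_F(V))=K(F)\oplus\widetilde K(V)$. Then $\widetilde K(V)$ is the limit of a tower, natural in $V$, whose layers are
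\begin{equation}\label{eq:layers}
\Sigma\,THH(F;V^{\otimes_Fw})_{hC_w},\qquad w\geq1.
\end{equation}
We shall choose $V$ so that all these layers vanish.

Let $F:=k(x_1,x_2,\ldots)$ and $\epsilon_j:=x_j\otimes1-1\otimes x_j\in F\otimes_kF$. Let $I$ be the right $F$-vector space whose basis consists of the monomials in $\epsilon_1^{-1},\epsilon_2^{-1},\ldots$, including $1$. Let $\epsilon_j$ act on $I$ by multiplication on the monomials which involve $\epsilon_j^{-1}$, and by zero on the others. Each element of $I$ is killed by a power of the ideal $(\epsilon_1,\epsilon_2,\ldots)$. Hence every nonzero polynomial over $k$ in the operators $x_j+\epsilon_j$ is invertible on $I$, and $I$ becomes a bimodule.

\smallskip
\emph{We have $THH(F;I)=0$.} The ring $F\otimes_kF$ is a localization of $F[\epsilon_1,\epsilon_2,\ldots]$. So the Hochschild homology $HH(F/k;I)$ is the colimit over $m$ of the Koszul complexes of $\epsilon_1,\ldots,\epsilon_m$ on $I$. The $m$-th complex has homology only in degree $m$, so the colimit is acyclic. Now $THH(F;I)$ is a connective $THH(k)$-module, $\pi_0THH(k)=k$, and
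\[
THH(F;I)\otimes_{THH(k)}k\simeq HH(F/k;I)=0.
\]
A lowest nonzero homotopy group would survive this base change. This proves the claim.

\smallskip
Call a bimodule $N$ \emph{unipotent} if it has an exhaustive filtration $0=N_0\subseteq N_1\subseteq\cdots$ whose quotients are direct sums of copies of the diagonal bimodule $F$. The bimodule $I$ is unipotent. Unipotent bimodules are closed under direct sums, quotients and $\otimes_F$. By the claim,
\begin{equation}\label{eq:vanishing}
THH(F;N\otimes_FI)=0\quad\text{for every unipotent }N.
\end{equation}

Consider the complex, placed in degrees $2$ and $1$,
\[
V:=\Big(I\too\bigoplus_{j\geq1}I\Big),\qquad v\mapsto(\epsilon_jv)_j.
\]
Each $V^{\otimes_Fw}$ is a bounded complex whose terms have the form $N\otimes_FI$ with $N$ unipotent. By \eqref{eq:layers} and \eqref{eq:vanishing}, we get $\widetilde K(V)=0$.

On the other hand $H(V)=F[2]\oplus Q[1]$, where $Q$ is the unipotent bimodule defined by the exact sequence
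\[
0\too F\too I\too\bigoplus_{j\geq1}I\too Q\too0.
\]
Tensor this sequence with a unipotent bimodule $N$ and apply \eqref{eq:vanishing}. This gives $THH(F;N\otimes_FQ)\simeq\Sigma^2THH(F;N)$. Now $H(V)^{\otimes_Fw}$ is a sum of bimodules $Q^{\otimes_Fa}[2w-a]$ with $0\leq a\leq w$, and
\[
THH\big(F;Q^{\otimes_Fa}[2w-a]\big)\simeq\Sigma^{2w+a}THH(F).
\]
So the $w$-th layer \eqref{eq:layers} for $H(V)$ has no homotopy below degree $2w+1$, and
\[
\pi_3\widetilde K(H(V))\simeq\pi_0THH(F;H_2(V))=F.
\]

Let $\sigma$ be the automorphism of $(F,V)$ which is the identity on $F$ and left multiplication by $x_1$ on $V$. Let $\mathbf e$ be the constant sequence $\sigma-1$, and put
\[
A:=\Tel_{\mathbf e}(C(V)).
\]
By Lemmas~\ref{lem:tel}(i) and~\ref{lem:normal} and Proposition~\ref{prop:regular}, the algebra $H(A)\simeq\Tel_{\mathbf e}(C(H(V)))$ is graded regular. Item (i) then follows from Lemma~\ref{lem:split}.

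By Proposition~\ref{prop:K}, we have $K_n(C(V))=K_n(F)$, and $\sigma-1$ acts on this group by zero. Lemma~\ref{lem:tel}(ii) gives (ii). Finally, $K_3(C(H(V)))=K_3(F)\oplus F$. The element $\sigma-1$ acts by zero on the first summand and by the unit $x_1-1$ on the second. Hence $K_3(H(A))\simeq F$, which is (iii). \qed

\subsection*{Proof of Corollary \ref{cor:nogo}}
We follow Schlichting's argument \cite{Schlichting}. Let $B$ be a dg $k$-algebra. Let $\cF$ be a small $k$-linear Frobenius category of cofibrant perfect $B$-modules with stable category $\perf(B)$, and let $\cP\subseteq\cF$ be its subcategory of projective-injective objects. Then $\perf(B)\simeq\cD^b(\cF)/\cD^b(\cP)$ by \cite{KV}. Waldhausen's fibration theorem gives an exact sequence
\[
K_3(\cP)\too K_3(\cF)\too K_3(B)\too K_2(\cP)\too K_2(\cF).
\]
If the functors $K'_2,K'_3$ existed, we would have a second exact sequence with the same first and last maps, and with $K'_3(\perf(B))$ in the middle. So $K'_3(\perf(B))$ would vanish if and only if $K_3(B)$ does. Taking $B=A$ and $B=H(A)$ contradicts Theorem~\ref{thm:field}. In characteristic zero $K_3(H(A))$ is a nonzero $\bbQ$-vector space, so the same argument works after tensoring with $\bbQ$. \qed

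\subsection*{Proof of Proposition \ref{prop:HC}}
Take $V=V_W$ in Step~II. The dg category $\cS$ is Morita equivalent to the dg endomorphism algebra $B$ of the mapping cone of $P_1\to P_2$. Give $F$ weight $0$ and $V^*$ weight $-1$. Then $B$ is concentrated in weights $0$ and $-1$, and its part of weight $0$ is quasi-isomorphic to $F$ by evaluation at the object $2$. Hence $HC_n(\cS)\to HC_n(F)$ is surjective, and its kernel is a direct sum of eigenspaces of $s$ with eigenvalues $2^w$, $w<0$.

By Lemma~\ref{lem:cofiber}, every element of the kernel or cokernel of $HC_n(T^+)\to HC_n(C(V_W))$ is therefore killed by $p_i$ for all large $i$. So $HC_n(A_W)$ is the colimit of the groups $HC_n(T^+)$ along the $e_i$. As in \S\ref{sec:proof}, only the part of weight one contributes, and this part is $HH_n(F;V_W)$. We conclude by Proposition~\ref{prop:VW}(ii) and Lemma~\ref{lem:q}. \qed

\end{document}
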